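\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\UU}{\mathcal U}
\newcommand{\KK}{\mathcal K}
\newcommand{\ec}{\prec_\exists}
\newcommand{\dist}{\operatorname{dist}}

\title{Existential Ax--Kochen--Ershov principles for\\ real valued fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two existential Ax--Kochen--Ershov principles for non-discrete valuations of rank one in characteristic $p$. Both allow imperfect residue fields and arbitrary transcendence degree, and neither assumes resolution of singularities.

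The first concerns extremal fields of finite $p$-degree whose residue field has finitely many Artin--Schreier extensions; it implies that these fields are existentially closed in all their immediate extensions. The second holds for all henselian fields, with the residue field replaced by a ring $\OO/\pi\OO$. We also show that this ring determines a complete field of countable type up to isomorphism.
\end{abstract}

\section{Introduction}\label{In}

Let $K\subset L$ be an extension of valued fields. We write $K\ec L$, and call $K$ {\bf existentially closed} in $L$, if every existential sentence in the language of valued fields, with parameters in $K$, that holds in $L$ also holds in $K$. When $K$ is henselian of residue characteristic zero, the theory of Ax--Kochen and Ershov shows that $K\ec L$ as soon as the same relation holds between the value groups and between the residue fields. This implication is the {\bf existential Ax--Kochen--Ershov principle}.

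In characteristic $p$, F.-V. Kuhlmann proved the principle for tame fields, that is, for perfect henselian defectless fields \cite{K16}; see \cite{KP} for separably tame fields. He also showed that an imperfect henselian defectless field need not be existentially closed in its immediate extensions \cite{K01}. A candidate for the missing hypothesis is extremality \cite{Er}, \cite{AKP}, \cite{AK}. A valued field $K$ with valuation ring $\OO_K$ is {\bf extremal} if for every $f\in K[X_1,\dots,X_N]$ the function $|f|$ has a minimum on $\OO_K^N$. Whether imperfect extremal fields satisfy the principle has remained open, even for immediate extensions. This question is part of the problem of axiomatizing $\mathbb F_p((t))$.

In this paper all valuations are of rank one. A {\bf real valued field} is a field with a non-trivial non-archimedean absolute value, and in an extension of such fields the absolute value is extended as well. Our main results are the following.

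\medskip
(1) A positive answer to the question above for a class of residue fields that contains all separably closed fields, all fields with small absolute Galois group and, by \cite{CKS}, all NTP$_2$ fields.

\begin{theorem}\label{thA}
Let $K$ be a non-discrete extremal real valued field of characteristic $p$ with $[K:K^p]<\infty$. Assume that its residue field $\tilde K$ has only finitely many Artin--Schreier extensions. Let $L$ be a real valued extension of $K$ such that $\tilde K$ is existentially closed in $\tilde L$. Then $K\ec L$.

In particular, $K$ is existentially closed in each of its immediate extensions.
\end{theorem}

(2) A principle with no hypothesis on the defect, the $p$-degree or the residue field.

\begin{theorem}\label{thB}
Let $K\subset L$ be real valued fields of characteristic $p$, with $K$ henselian and non-discrete. Fix $\pi\in K$ with $0<|\pi|<1$. The following are equivalent:
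\begin{enumerate}
\item[(a)] $K\ec L$;
\item[(b)] $L$ is separable over $K$, and every finite system of polynomial congruences modulo $\pi$ with coefficients in $\OO_K$ that is solvable in $\OO_L$ is solvable in $\OO_K$.
\end{enumerate}
\end{theorem}

(3) A rigidity theorem. We say that a complete field $E$ is {\bf of countable type} if some countably generated extension of $E^p$ is dense in $E$. This holds if $[E:E^p]<\infty$, and also if $E$ has a countable dense subset.

\begin{theorem}\label{thC}
Let $E$ and $L$ be complete real valued fields of characteristic $p$, with $E$ of countable type. Let $\pi\in\OO_E$ and $\pi'\in\OO_L$ be non-zero non-units. If the rings $\OO_E/\pi\OO_E$ and $\OO_L/\pi'\OO_L$ are isomorphic, then so are $\OO_E$ and $\OO_L$.
\end{theorem}

It follows that the continuous first-order theory of any complete non-discrete field of characteristic $p$ is determined by the first-order theory of $\OO/\pi\OO$ (Corollary \ref{metric}).

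Theorem \ref{thA} does not answer the question for all extremal fields. It leaves out valuations of higher rank and residue fields with infinitely many Artin--Schreier extensions. In particular, it does not give the decidability of $\mathbb F_p((t))$.

\medskip
\noindent{\bf Notation.} From now on all fields have characteristic $p>0$, the letter $q$ denotes a power of $p$, and $\wp(X)=X^p-X$. For a real valued field $K$ we denote by $\OO_K$, $\mm_K$, $\tilde K$ and $\hat K$ its valuation ring, maximal ideal, residue field and completion. For $0<\rho<1$ we put
$$
\OO_{K,\rho}=\OO_K/\{a\ |\ |a|\le\rho\}.
$$
A {\bf system over $K$} is a finite tuple $g=(g_1,\dots,g_m)$ of elements of $K[X_1,\dots,X_N]$. A {\bf zero of $g$ in a ring $R$} is a common zero in $R^N$. The absolute value of a tuple is the maximum of the absolute values of its entries.

\medskip
Here is the plan of the paper. In \S\ref{Ultra} we express existential closedness in terms of systems and of metric ultrapowers. In \S\ref{Approx} we introduce $\gamma$-embeddings, which are maps that respect the field operations up to a relative error $\gamma<1$. In \S\ref{Correct} we prove that a $\gamma$-embedding is close to a true embedding, however close $\gamma$ is to $1$ (Theorem \ref{straight}). All three theorems rest on this fact. Theorems \ref{thB} and \ref{thC} are deduced in \S\ref{Trunc}.

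Theorem \ref{thA} is proved in \S\S\ref{Descent}--\ref{Key}. In \S\ref{Descent} we show that existential closedness descends from $K(b^{1/p})$ to $K$. We move an embedding along the family $y^p-u^{p-1}y=b$, $|u|<1$, and use extremality to reach a parameter with $|u|=1$. In \S\ref{Key} we lower the transcendence degree, at the cost of a purely inseparable extension of $K$, by specializing to a root of a key polynomial.

Our results and methods are related to earlier work as follows.
\begin{enumerate}
\item For imperfect residue fields the principle was known for extensions without transcendence defect of henselian defectless fields \cite{K16}. Existential theories without parameters are treated in \cite{AF}. A uniformizer is allowed as a parameter in \cite{ADF}, assuming a consequence of local uniformization.
\item Principles relative to $\OO/\pi\OO$ were introduced by Jahnke and Kartas \cite{JK}, and extended in \cite{JS}, \cite{JKV}. Those papers obtain elementary equivalence and elementary embeddings, but they concern (roughly) deeply ramified fields, which in our setting are the fields with perfect completion. Theorem \ref{thB} removes this restriction from the existential statement in rank one. For metric valued fields of residue characteristic zero, see Hils and Ludwig \cite{HL}.
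\item For discrete fields Theorem \ref{thC} follows from Cohen's theorem \cite{Co}, and for perfect fields from tilting \cite{Sch}. Our proof uses the Frobenius iteration common to both. The almost orthogonal $p$-bases of \S\ref{Correct} are an elementary counterpart of results of Gabber and Ramero on the cotangent complex of a valuation ring \cite[Chapter 6]{GR}.
\item The deformation of a purely inseparable extension into an Artin--Schreier extension is classical, and is central to \cite{K10}. In \S\ref{Key} we use Temkin's inseparable uniformization of curves \cite{Te}, and the minimal degree argument from the theory of key polynomials and minimal pairs \cite{ML}, \cite{APZ}, \cite{HMOS}.
\end{enumerate}

\section{Systems of equations and metric ultrapowers}\label{Ultra}

All our ultrafilters are countably incomplete. The {\bf metric ultrapower} $K_\UU$ of a real valued field $K$ is the ring of bounded families $(a_i)$ of elements of $K$, modulo those with $\lim_\UU|a_i|=0$. With the absolute value $\lim_\UU|a_i|$ it is a complete real valued field containing $\hat K$.

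\begin{remark}\label{caution}
An element of $\OO_{K_\UU}$ need not be represented by a family of elements of $\OO_K$, since $|a_i|$ may tend to $1$ from above. We deal with this point in the proof of Theorem \ref{thB} and in Lemma \ref{closed}.
\end{remark}

\begin{lemma}\label{syntax}
Let $K\subset F$ be real valued fields.
\begin{enumerate}
\item[(1)] We have $K\ec F$ if and only if every system over $K$ with a zero in $\OO_F$ has a zero in $\OO_K$.
\item[(2)] If $K\ec F$ and $K$ is non-discrete, then $\hat F$ embeds isometrically over $\hat K$ in some $K_\UU$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition is clearly necessary. Conversely, consider a tuple in $F$ satisfying finitely many conditions of the form $f=0$, $f\ne0$, $|f|\le|h|$ or $|f|<|h|$, where $f,h$ are polynomials over $K$. Fix a non-zero $\pi\in\mm_K$. After scaling the variables by a power of $\pi$, the tuple lies in $\OO_F$. We now introduce new variables $Y$ ranging over the valuation ring. Replace $f\ne0$ by $fY=\pi^m$. Replace $|f|\le|h|$ by $f=hY$. Replace $|f|<|h|$ by $hY=\pi^m$ and $f^m=\pi h^mY'$. For large $m$ the resulting system has a zero in $\OO_F$, and each of its zeros in $\OO_K$ satisfies the original conditions.

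(2) The valued field $F$ embeds over $K$ in an ordinary ultrapower of $K$. Let $(a_i)$ represent the image of $a\in F$. Comparisons with elements of $K$ are preserved and $|K^*|$ is dense in $\mathbb R_{>0}$, so $\lim_\UU|a_i|=|a|$. We obtain an isometric embedding $F\to K_\UU$, which extends to $\hat F$.
\end{proof}

\section{Approximate embeddings and $p$-pure extensions}\label{Approx}

In this section $E$ and $L$ are real valued fields and $0<\gamma<1$. Subfields are allowed to be trivially valued.

\begin{definition}
A map $\varphi:E\to L$ is a {\bf $\gamma$-embedding} if for all $a,b\in E$ we have $|\varphi(a)|=|a|$,
$$
|\varphi(a+b)-\varphi(a)-\varphi(b)|\le\gamma\max\{|a|,|b|\}\quad\text{and}\quad
|\varphi(ab)-\varphi(a)\varphi(b)|\le\gamma|ab|.
$$
Two maps $\varphi,\psi:E\to L$ are {\bf $\gamma$-close} if $|\varphi(a)-\psi(a)|\le\gamma|a|$ for all $a$.
\end{definition}

A map that is $\gamma$-close to a $\gamma$-embedding is again a $\gamma$-embedding. By the ultrametric inequality, a $\gamma$-embedding satisfies
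\begin{equation}\label{sums}
\Big|\varphi\Big(\sum_i\prod_ja_{ij}\Big)-\sum_i\prod_j\varphi(a_{ij})\Big|\le\gamma\max_i\Big|\prod_ja_{ij}\Big|
\end{equation}
for every finite sum of non-empty products. Writing $a=a'+(a-a')$ gives
\begin{equation}\label{cont}
|\varphi(a)-\varphi(a')|\le\max\{|a-a'|,\gamma|a|,\gamma|a'|\}.
\end{equation}

\begin{lemma}\label{dense}
Let $D_0$ be a dense subfield of $D$ and $\chi:D_0\to L$ a $\delta$-embedding. Let $\bar\chi:D\to L$ be a map such that for each $a\in D$ there is $a'\in D_0$ with
$$
|a-a'|\le\delta|a|\quad\text{and}\quad|\bar\chi(a)-\chi(a')|\le\delta|a|.
$$
Then $\bar\chi$ is a $\delta$-embedding.
\end{lemma}

\begin{proof}
Clearly $|\bar\chi(a)|=|a|$. Put $M=\max\{|a|,|b|\}$. The elements $(a+b)'$ and $a'+b'$ differ by at most $\delta M$. By (\ref{cont}), each of
$$
\bar\chi(a+b),\quad\chi((a+b)'),\quad\chi(a'+b'),\quad\chi(a')+\chi(b'),\quad\bar\chi(a)+\bar\chi(b)
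$$
is within $\delta M$ of the next. The same argument with $M=|ab|$ applies to products.
\end{proof}

The next lemma uses the averaging of conjugates, as in \cite{Ax}.

\begin{lemma}\label{orth}
Let $D$ be a complete subfield of $E$. Let $x\in E$ satisfy $x^p\in D$ and $0<|x|\le c\dist(x,D)$. Then for all $a_0,\dots,a_{p-1}\in D$,
$$
\Big|\sum_{j<p}a_jx^j\Big|\ge c^{1-p}\max_j|a_jx^j|.
$$
\end{lemma}

\begin{proof}
Note that $c\ge1$. We may assume that $P=\sum a_jX^j$ is non-zero. Let $\beta$ be a root of $P$ in an algebraic closure of $D(x)$, and let $d<p$ be its degree over $D$. Every $D$-automorphism of this closure is isometric and fixes $x$. Hence the $d$ conjugates of $\beta$ are all at the same distance from $x$. Their mean lies in $D$, so $|x-\beta|\ge\dist(x,D)\ge|x|/c$. If $|\beta|>|x|$ then $|x-\beta|=|\beta|$. In all cases $|x-\beta|\ge\max\{|x|,|\beta|\}/c$. Take the product over the roots of $P$ and use the multiplicativity of the Gauss norm of radius $|x|$.
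\end{proof}

\begin{definition}
An extension $K\subset E$ of complete fields is {\bf $p$-pure} if for all $c,c_1,\dots,c_m\in K$ we have
$$
\dist\Big(c,\sum_ic_iE^p\Big)=\dist\Big(c,\sum_ic_iK^p\Big).
$$
\end{definition}

The extension $\mathbb F_p\subset E$ is always $p$-pure. We will need two other cases.

\begin{lemma}\label{pure}
An extension $K\subset E$ of complete real valued fields is $p$-pure under each of the following assumptions:
\begin{enumerate}
\item[(1)] there is a $\gamma$-embedding $\varphi:E\to K_\UU$ that is the identity on $K$;
\item[(2)] $K$ has a finite $p$-basis consisting of units whose residues are $p$-independent in $\tilde E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=\sum c_iK^p$. We may assume that $c\notin V$.

(1) Take $C>1$ with $C\gamma<1$. Choose a flag in $V$, extend it by $V+cK^p$, and take at each step a representative of nearly minimal absolute value. Since $K^p$ is complete, this gives a basis $e_1,\dots,e_r$ of $V$ and an element $e_0\in c+V$ such that
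\begin{equation}\label{Corth}
\Big|\sum_{i=0}^re_ia_i^p\Big|\ge C^{-1}\max_i|e_ia_i^p|
\end{equation}
for all $a_i\in K$. The same inequality then holds for all $a_i\in K_\UU$.

An element of $c+\sum c_iE^p$ has the form $y=\sum e_ia_i^p$ with $a_i\in E$ and $a_0=1$. Put $M=\max|e_ia_i^p|$. By (\ref{sums}), $\varphi(y)$ is within $\gamma M<M/C$ of $\sum e_i\varphi(a_i)^p$. By (\ref{Corth}),
$$
|y|=|\varphi(y)|\ge M/C\ge|e_0|/C\ge\dist(c,V)/C.
$$
Now let $C$ tend to $1$.

(2) The monomials in the $p$-basis with exponents smaller than $p$ form an orthonormal basis of $K$ over $K^p$, and they remain orthonormal over $E^p$. The saturated submodule $V\cap\OO_K$ is a direct summand of the finite free $\OO_{K^p}$-module $\OO_K$. A change of basis that is invertible over $\OO_{K^p}$ therefore gives a basis of $K$ that contains a basis of $V$ and is still orthonormal over $K^p$ and over $E^p$. Both distances are read off from the coordinates of $c$ in this basis.
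\end{proof}

\section{Correcting an approximate embedding}\label{Correct}

Throughout this section $K\subset E$ is a $p$-pure extension of complete fields of countable type, $L$ is complete, and $\varphi:E\to L$ is a $\gamma$-embedding whose restriction to $K$ is a ring homomorphism.

\begin{proposition}\label{improve}
Let $C>1$ satisfy $C^2\gamma<1$. There is a $C^2\gamma^p$-embedding $E\to L$ that is $C\gamma$-close to $\varphi$ and agrees with $\varphi$ on $K$.
\end{proposition}

\begin{proof}
For $1\le s\le C$, call $(D,\chi)$ a {\bf pair of size $s$} if $E^p\subset D\subset E$ is a field, $\chi:D\to L$ is an $s^2\gamma^p$-embedding that is $s\gamma$-close to $\varphi$, and
\begin{equation}\label{frob}
\chi(a^p)=\varphi(a)^p\quad\text{for all }a\in E.
\end{equation}
Note that $s^2\gamma^p<\gamma$ and $s\gamma<1$. Raising the inequalities satisfied by $\varphi$ to the $p$-th power and using (\ref{sums}), we see that (\ref{frob}) defines a pair of size $1$ with $D=E^p$. We enlarge it in two ways.

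\smallskip
\noindent{\bf Adjoining an element.} Let $(D,\chi)$ be a pair of size $s$ with $D$ complete, and let $t>1$ with $st\le C$. Take $x\in E$ with
\begin{equation}\label{nearmin}
0<|x|\le t^{1/(p-1)}\dist(x,D).
\end{equation}
Extend $\chi$ to $D(x)$ by
\begin{equation}\label{extend}
\chi'\Big(\sum_{j<p}a_jx^j\Big)=\sum_{j<p}\chi(a_j)\varphi(x)^j.
\end{equation}
We claim that $(D(x),\chi')$ is a pair of size $st$. Put $\delta=s^2\gamma^p$, and let $a=\sum a_jx^j$ and $b=\sum b_jx^j$. By Lemma \ref{orth}, $|a_jx^j|\le t|a|$ and $|b_jx^j|\le t|b|$ for all $j$. By (\ref{sums}),
$$
|\chi'(a)-\varphi(a)|\le s\gamma\max_j|a_jx^j|\le st\gamma|a|.
$$
In particular $|\chi'(a)|=|a|$. The error in the additivity of $\chi'$ is at most $t\delta\max\{|a|,|b|\}$. The coefficient of $x^j$ in $ab$ is
$$
\sum_{i+i'=j}a_ib_{i'}+x^p\sum_{i+i'=j+p}a_ib_{i'}.
$$
Apply (\ref{sums}) to $\chi$ and use the exact equality $\chi(x^p)=\varphi(x)^p$. We obtain
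$$
|\chi'(ab)-\chi'(a)\chi'(b)|\le\delta\max_{i,i'}|a_ib_{i'}x^{i+i'}|\le t^2\delta|ab|,
$$
which proves the claim.

\smallskip
\noindent{\bf Passing to the closure.} Let $(D,\chi)$ be a pair of size $s$. Any extension of $\chi$ to the closure of $D$ as in Lemma \ref{dense}, with $\delta=s^2\gamma^p$, is again a pair of size $s$. Indeed, it is $s\gamma$-close to $\varphi$ by (\ref{cont}), because $\delta<\gamma$.

\smallskip
Now fix $t_1,t_2,\ldots>1$ with $\prod t_i\le C^{1/2}$, and choose $z_1,z_2,\ldots\in K$ such that $K^p(z_1,z_2,\dots)$ is dense in $K$. Put $K_i=K^p(z_1,\dots,z_i)$ and $E_i=E^pK_i$. These fields are complete. We omit those $z_i$ that lie in $K_{i-1}$. By $p$-purity, $\dist(z_i,E_{i-1})=\dist(z_i,K_{i-1})>0$. Hence some $x_i\in z_i+K_{i-1}$ satisfies (\ref{nearmin}) with $D=E_{i-1}$ and $t=t_i$.

Adjoining the $x_i$ one after another gives a pair $(\bigcup E_i,\chi)$ of size $C^{1/2}$. Since $\varphi$ is a homomorphism on $K$, formulae (\ref{frob}) and (\ref{extend}) show that $\chi=\varphi$ on each $K_i$. Moreover $K\cap E_i=K_i$ by $p$-purity. As $\bigcup K_i$ is dense in $K$, we may pass to the closure $D$ of $\bigcup E_i$ in such a way that $\chi=\varphi$ on $K$.

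Finally, some countably generated extension of $D$ is dense in $E$. Adjoin its generators one at a time, each modified by an element of the preceding field so that (\ref{nearmin}) holds with $t=t_i$. Passing to the closure once more gives a pair $(E,\chi)$ of size $C$.
\end{proof}

\begin{theorem}\label{straight}
For every $\gamma'\in(\gamma,1)$ there is an isometric ring embedding $\psi:E\to L$ that is $\gamma'$-close to $\varphi$ and agrees with $\varphi$ on $K$.
\end{theorem}

\begin{proof}
Choose $C>1$ with $C\gamma\le\gamma'$ and $\eta:=C^2\gamma<1$. Put $\gamma_n=\eta^n\gamma$, so that $C^2\gamma_n^p\le\gamma_{n+1}$. Starting from $\varphi_0=\varphi$, Proposition \ref{improve} gives $\gamma_n$-embeddings $\varphi_n$ that agree with $\varphi$ on $K$, such that $\varphi_{n+1}$ is $C\gamma_n$-close to $\varphi_n$. Since $L$ is complete, they converge pointwise. The limit is additive, multiplicative, isometric and $C\gamma$-close to $\varphi$.
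\end{proof}

\section{Valued fields and their truncated valuation rings}\label{Trunc}

A non-zero element of $\OO_{E,\rho}$ has a well defined absolute value. Thus it makes sense to call a homomorphism $\OO_{E,\rho}\to\OO_{L,\rho}$ isometric.

\begin{lemma}\label{lift}
Let $E$ be non-discrete, let $\sigma:\OO_{E,\rho}\to\OO_{L,\rho}$ be an isometric ring homomorphism, and let $\rho<\gamma<1$. There is a $\gamma$-embedding $\varphi:E\to L$ with the following properties.
\begin{enumerate}
\item[(1)] For $a\in\OO_E$, the element $\varphi(a)$ represents $\sigma(a)$.
\item[(2)] If $\sigma$ is onto, then for each $c\in L$ there is $a\in E$ with $|\varphi(a)-c|\le\gamma|c|$.
\item[(3)] If $K$ is a common non-discrete subfield of $E$ and $L$, and $\sigma$ is $\OO_K$-linear, then $\varphi$ can be taken to be the identity on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\tau\in\mm_E$ with $\rho<\gamma|\tau|^2$, and a representative $\tau'$ of $\sigma(\tau)$. Write each non-zero $a\in E$ as $a=\tau^nu$ with $|\tau|<|u|\le1$. Put $\varphi(a)=\tau'^nu'$, where $u'$ is a representative of $\sigma(u)$, and put $\varphi(0)=0$. Then $|\varphi(a)|=|a|$. For every $m\in\mathbb Z$ and $a\in\tau^m\OO_E$, the element $\varphi(a)/\tau'^m$ represents $\sigma(a/\tau^m)$. The case $m=0$ is (1).

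Taking $m$ as large as possible, we see that the relative error of $\varphi$ is at most $\rho/|\tau|$ for sums and $\rho/|\tau|^2$ for products. So $\varphi$ is a $\gamma$-embedding. For (2), write $c\ne0$ as $\tau'^nu'$ with $|\tau|<|u'|\le1$, and lift $u'$ through $\sigma$. For (3), take $\tau=\tau'\in K$, and $u'=u$ whenever $u\in K$.
\end{proof}

\begin{proposition}\label{iso}
Let $E$ and $L$ be complete, with $E$ non-discrete and of countable type. If $\OO_{E,\rho}$ and $\OO_{L,\rho}$ are isometrically isomorphic, then so are $E$ and $L$.
\end{proposition}

\begin{proof}
Take $\varphi$ as in Lemma \ref{lift}. It is $\gamma$-close to the identity on $\mathbb F_p$, so we may redefine it to be the identity there. Let $\psi$ be given by Theorem \ref{straight} with $K=\mathbb F_p$. By Lemma \ref{lift} (2), for each $c\in L$ some element of $\psi(E)$ is within $\gamma'|c|$ of $c$. Iterating, we find that $\psi(E)$ is dense in $L$. It is also complete, so $\psi(E)=L$.
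\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
The field $E$ is discrete if and only if $\OO_E/\pi\OO_E$ is artinian, and likewise for $L$. In that case $E$ and $L$ are Laurent series fields over isomorphic residue fields \cite{Co}.

Assume that both are non-discrete, and rescale the absolute value of $L$ so that $|\pi'|=|\pi|$. Put $v(a)=\log|a|/\log|\pi|$. Since the value group is dense, every non-zero element $a$ of $A=\OO_E/\pi\OO_E$ satisfies
\begin{equation}\label{value}
v(a)=\sup\Big\{\frac mn\ \Big|\ \text{there is }w\in A\text{ with }a\in w^mA\text{ and }w^n=0\Big\}.
\end{equation}
The same formula holds for $L$. Hence the given isomorphism is isometric, and Proposition \ref{iso} applies.
\end{proof}

We refer to \cite{BY} for valued fields as structures in continuous logic.

\begin{corollary}\label{metric}
Let $K$ and $L$ be complete non-discrete real valued fields. Let $\pi\in K$ and $\pi'\in L$ satisfy $0<|\pi|=|\pi'|<1$. If the rings $\OO_K/\pi\OO_K$ and $\OO_L/\pi'\OO_L$ are elementarily equivalent, then $K$ and $L$ are elementarily equivalent as metric valued fields.
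\end{corollary}

\begin{proof}
By the Keisler--Shelah theorem, the two rings have isomorphic ultrapowers $A$ and $A'$ along some $\UU$. On $A$, formula (\ref{value}) computes $\lim_\UU v$; put $v(0)=1$. Let $\rho=|\pi|^{1/2}$. The ring $\OO_{K_\UU,\rho}$ is the localization of $A/\{v\ge1/2\}$ at the elements with $v=0$, and similarly for $L$. We obtain an isometric isomorphism $\OO_{K_\UU,\rho}\cong\OO_{L_\UU,\rho}$.

Apply the L\"owenheim--Skolem theorem alternately on the two sides. This gives elementary metric substructures of $K_\UU$ and $L_\UU$, with countable dense subsets, whose truncated rings correspond under this isomorphism. They are isometrically isomorphic by Proposition \ref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Clearly (a) implies (b). Assume (b), and let $g$ be a system over $K$ with a zero $a\in\OO_L^N$. By Lemma \ref{syntax}, we must find a zero in $\OO_K$. Replace the pair $(L,K)$ by a countable elementary substructure containing $\pi$, $a$ and the coefficients of $g$. All the hypotheses are preserved, and now $\hat K$ and $\hat L$ are of countable type.

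Let $\UU$ be a non-principal ultrafilter on $\mathbb N$, let $R$ be the image of $\OO_K^{\mathbb N}$ in $K_\UU$, and put $\rho=|\pi|$. Enumerate the polynomial relations over $\OO_K$ among the elements of $\OO_L$. By (b), the first $n$ of them can be solved in $\OO_K$ modulo $\pi$. These solutions define an $\OO_K$-algebra homomorphism $\OO_L\to R/\pi R$, and hence a homomorphism
$$
\sigma:\OO_{\hat L,\rho}=\OO_{L,\rho}\longrightarrow\OO_{K_\UU,\rho}
$$
whose values are represented by elements of $R$. It is isometric, because it preserves divisibility relations with elements of $\OO_K$ and $|K^*|$ is dense.

Lemma \ref{lift} gives a $\gamma$-embedding $\hat L\to K_\UU$ that is the identity on $\hat K$. By Lemma \ref{pure} (1), the extension $\hat K\subset\hat L$ is $p$-pure. Let $\psi:\hat L\to K_\UU$ be the $\hat K$-embedding of Theorem \ref{straight}. Each coordinate of $\psi(a)$ is at distance less than $1$ from an element of $R$. Therefore $\psi(a)$ is represented by a sequence of points $a^{(n)}\in\OO_K^N$.

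Let $I\subset K[X]$ be the ideal of $a$. Since $K(a)$ is separable over $K$, there exist $f_1,\dots,f_r\in I\cap\OO_K[X]$, an $r\times r$ minor $J$ of their Jacobian matrix, and $h\in\OO_K[X]$, such that $hI\subset(f_1,\dots,f_r)$ and $h(a)J(a)\ne0$. Along $\UU$ we have $|f(a^{(n)})|\to0$, while $|h(a^{(n)})|$ and $|J(a^{(n)})|$ have positive limits. As $K$ is henselian, for $\UU$-almost all $n$ there is a zero of $f$ in $\OO_K^N$ within $|f(a^{(n)})|/|J(a^{(n)})|$ of $a^{(n)}$, and $h$ does not vanish at this zero. It is therefore a zero of $I$, and in particular of $g$.
\end{proof}

\section{Extremal fields and purely inseparable descent}\label{Descent}

By \cite{AKP} (see also \cite{AK}), an extremal field is henselian and defectless, and either its value group is a $\mathbb Z$-group, or its value group is divisible and its residue field is large. For a non-discrete real valued field the second alternative holds.

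\medskip
\noindent{\bf Notation.} Let $\KK$ denote the class of non-discrete extremal real valued fields $K$ such that $1<[K:K^p]<\infty$ and $\tilde K/\wp(\tilde K)$ is finite.

\medskip
Let $K\in\KK$, and lift a $p$-basis of $\tilde K$ to units $b_1,\dots,b_l$. Since $K$ is defectless with divisible value group, $[K:K^p]=[\tilde K:\tilde K^p]$. Thus $l\ge1$, and the $b_i$ form a $p$-basis of $K$ and of $\hat K$.

\begin{lemma}\label{closed}
Let $K\in\KK$ and let $g$ be a system over $K$.
\begin{enumerate}
\item[(1)] The function $|g|$ has a minimum on $\OO_K^N$.
\item[(2)] If $g$ has a zero in $\OO_{K_\UU}$, then it has a zero in $\OO_K$.
\item[(3)] The field $K(b_i^{1/p})$ belongs to $\KK$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $q\ge m$. The residues of $1,b_1,\dots,b_1^{q-1}$ are linearly independent over $\tilde K^q$. Hence $|\sum_jb_1^{j-1}g_j^q|=|g|^q$ on $\OO_K^N$, and extremality applies.

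(2) Fix a non-zero $\pi\in\mm_K$ and take $c\in K^*$. Let the family $(a^{(i)})$ represent the given zero. Then $\pi a^{(i)}\in\OO_K^N$ for $\UU$-almost all $i$, and $\lim_\UU|\pi a^{(i)}|\le|\pi|$. It follows that the infimum on $\OO_K^N$ of
$$
\max\{|g(Y/\pi)/c|,\ |Y|\}
$$
is at most $|\pi|$. By (1) it is attained at some $y$. Then $y/\pi\in\OO_K^N$ and $|g(y/\pi)|\le|c\pi|$. Since $c$ is arbitrary, the infimum of $|g|$ on $\OO_K^N$ is $0$, and we apply (1) again.

(3) The powers $b_i^{j/p}$, $0\le j<p$, form an orthonormal basis of $K'=K(b_i^{1/p})$ over $K$. In these coordinates a polynomial over $K'$ becomes a system over $K$, so $K'$ is extremal by (1). Neither the $p$-degree nor the absolute Galois group of the residue field changes.
\end{proof}

\begin{example}
The class $\KK$ contains fields with separably closed residue field for every $l\ge1$. Consider real valued fields having a $p$-basis of units $b_1,\dots,b_l$ with $p$-independent residues. This property is preserved by metric ultrapowers, strict henselizations and unions of chains. Start with $K_0=\mathbb F_p(b_1,\dots,b_l)(t^{\mathbb Q})$, with the $t$-adic absolute value. For $\alpha<\omega_1$, let $K_{\alpha+1}$ be the strict henselization of a metric ultrapower of $K_\alpha$ indexed by $\mathbb N$, and take unions at limit ordinals. Let $K=\bigcup K_\alpha$. A polynomial over $K$, together with a minimizing sequence for it, is defined over some $K_\alpha$, and the infimum is attained in $K_{\alpha+1}$. Thus $K\in\KK$.
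\end{example}

The next proposition is the main step in the proof of Theorem \ref{thA}.

\begin{proposition}\label{descent}
Let $K\in\KK$, let $b$ be one of the $b_i$, and put $K'=K(b^{1/p})$. Let $F$ be a finitely generated real valued extension of $K$ with $\tilde F$ separable over $\tilde K$. If $K'\ec FK'$, then $K\ec F$.
\end{proposition}

\begin{proof}
Let $g$ be a system with coefficients in $\OO_K$ and with a zero $a$ in $\OO_F$. For a real valued extension $M$ of $K$ and $u\in\OO_M$, put
$$
B_u(M)=\OO_M[y]/(y^p-u^{p-1}y-b).
$$
Expand the unknowns and the equations of $g$ in the basis $1,y,\dots,y^{p-1}$. We obtain a system $G(U,Z)$ over $K$ such that the zeros of $G(u,Z)$ in $\OO_M$ correspond to the zeros of $g$ in $B_u(M)$.

\smallskip
\noindent{\bf Claim.} For every non-zero $u\in\mm_K$, the system $G(u,Z)$ has a zero in $\OO_K$.

\smallskip
\noindent{\it Proof of Claim.} By Lemma \ref{syntax} (2), $\hat F$ embeds isometrically over $\hat K$ in some $K'_\UU$. Put $M=K_\UU$ and $z=b^{1/p}$. Then $1,z,\dots,z^{p-1}$ is an orthonormal basis of $K'_\UU$ over $M$. In particular, the residue of $b$ is not a $p$-th power in $\tilde M$. Hence $y^p-u^{p-1}y-b$ is irreducible modulo $\mm_M$. Therefore $B_u(M)$ is the valuation ring of a complete field $M_u$, with orthonormal basis $1,y,\dots,y^{p-1}$ over $M$.

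The $M$-linear map $K'_\UU\to M_u$ defined by $z^j\mapsto y^j$, $0\le j<p$, is isometric, and the two multiplication tables agree modulo $u^{p-1}$. So this map is a $|u|^{p-1}$-embedding. By composition we obtain a $|u|^{p-1}$-embedding $\hat F\to M_u$ that is the identity on $\hat K$.

The fields $\hat K$ and $\hat F$ have finite $p$-degree, and $\hat K\subset\hat F$ is $p$-pure by Lemma \ref{pure} (2). By Theorem \ref{straight} there is an isometric $K$-embedding $\psi:F\to M_u$. Now $\psi(a)$ is a zero of $g$ in $B_u(M)$, and the Claim follows from Lemma \ref{closed} (2).

\smallskip
Let $d$ be the order of $\tilde K/\wp(\tilde K)$. Since $\tilde K$ is infinite, we can choose $c_0,\dots,c_d\in\OO_K$ with distinct residues. Consider the system
\begin{equation}\label{big}
UV=1,\qquad G\Big(\frac U{c_i-c_j},Z_{ij}\Big)=0\quad(0\le i<j\le d),
\end{equation}
in the unknowns $U$, $V$ and the tuples $Z_{ij}$. Choose non-zero $u_n\in\mm_K$ with $|u_n|\to1$. By the Claim, (\ref{big}) has a solution with $U=u_n$, $V=1/u_n$ and all the $Z_{ij}$ in $\OO_K$. Since $|1/u_n|\to1$, these solutions define a zero in the valuation ring of a metric ultrapower of $K$. By Lemma \ref{closed} (2), the system (\ref{big}) has a zero in $\OO_K$. In other words, there is a {\it unit} $u$ such that $g$ has a zero in $B_{u/(c_i-c_j)}(K)$ for all $i<j$.

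Two of the $d+1$ elements $b(c_i/u)^p$ have residues that are congruent modulo $\wp(\tilde K)$. For this pair $i<j$, put $w=u/(c_i-c_j)$. Then the residue of $b/w^p$ lies in $\wp(\tilde K)$. By Hensel's lemma there is $e\in\OO_K$ with $e^p-e=b/w^p$. The assignment $y\mapsto we$ defines an $\OO_K$-algebra homomorphism $B_w(K)\to\OO_K$. Hence $g$ has a zero in $\OO_K$, and we conclude by Lemma \ref{syntax} (1).
\end{proof}

\begin{corollary}\label{descentq}
Let $K$ and $F$ be as in Proposition \ref{descent}. If $K^{1/q}\ec FK^{1/q}$ for some $q$, then $K\ec F$.
\end{corollary}

\begin{proof}
There is a chain $K=K_0\subset\dots\subset K_r=K^{1/q}$ in which each step replaces one element of the $p$-basis by its $p$-th root. All the $K_i$ lie in $\KK$ by Lemma \ref{closed} (3). The residue field of $FK_i$ is $\tilde F\otimes_{\tilde K}\tilde K_i$, which is separable over $\tilde K_i$. Apply Proposition \ref{descent} $r$ times.
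\end{proof}

\section{Key polynomials and induction on the transcendence degree}\label{Key}

An extension $\kappa\subset F$ of real valued fields is {\bf valuation-algebraic} if $\tilde F$ is algebraic over $\tilde\kappa$ and $|F^*|/|\kappa^*|$ is a torsion group. We first show that a simple extension of this kind can be specialized without enlarging the residue field.

\begin{proposition}\label{keypol}
Let $\kappa\subset\kappa(T)$ be valuation-algebraic, and let $g$ be a system over $\kappa$ with a zero in $\OO_{\kappa(T)}$. There is a finite real valued extension $E$ of $\kappa$ such that $g$ has a zero in $\OO_E$ and $\tilde E$ embeds over $\tilde\kappa$ in the residue field of $\kappa(T)$.
\end{proposition}

\begin{proof}
We may assume that $T$ is transcendental over $\kappa$. Extend the absolute value to an algebraic closure $\Omega$ of $\kappa(T)$, and let $\bar\kappa$ be the algebraic closure of $\kappa$ in $\Omega$. The extension $\bar\kappa\subset\Omega$ is immediate. Hence the set $\{|T-\beta|\ |\ \beta\in\bar\kappa\}$ has no smallest element.

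Write the coordinates of the given zero as $P_i(T)/Q_i(T)$, with $P_i,Q_i\in\kappa[X]$. Let $\rho$ be the minimum of $|T-\beta|$, where $\beta$ runs over $0$ and the roots of the non-zero $P_i$ and $Q_i$. Among the elements $\theta\in\bar\kappa$ with $|T-\theta|<\rho$, choose one of smallest degree over $\kappa$. Its minimal polynomial plays the role of a key polynomial. Put $E=\kappa(\theta)$.

Let $P\in\kappa[X]$ be non-zero, and assume either that $P$ is one of the $P_i,Q_i$, or that $\deg P<[E:\kappa]$. Every root $\beta$ of $P$ satisfies $|T-\beta|\ge\rho$, by the choice of $\rho$ in the first case and by the choice of $\theta$ in the second. Therefore
\begin{equation}\label{ratio}
\frac{P(\theta)}{P(T)}=\prod_\beta\Big(1+\frac{\theta-T}{T-\beta}\Big)\in1+\mm_\Omega.
\end{equation}
The first case shows that the elements $P_i(\theta)/Q_i(\theta)$ are defined and lie in $\OO_E$; they form a zero of $g$. Every unit of $\OO_E$ is of the form $P(\theta)$ with $\deg P<[E:\kappa]$, and by (\ref{ratio}) it has the same residue as $P(T)$.
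\end{proof}

We will use the following theorem of Temkin \cite[\S3.2]{Te}. Let $x$ be a point of type 1 or 4 on a smooth analytic curve over a complete real valued field $k$, and assume that its completed residue field $\mathcal H(x)$ is not finite over $k$. Then there are a finite purely inseparable extension $k'$ of $k$ and a finite separable extension $\ell$ of $k'$ such that, after base change to $k'$, the point above $x$ has a neighbourhood isomorphic to a closed disc over $\ell$.

\begin{lemma}\label{temkin}
Let $\kappa$ be a real valued field with $[\kappa:\kappa^p]<\infty$, and let $F$ be a finitely generated valuation-algebraic extension of $\kappa$ of transcendence degree one. For some $q$, the completion of $F\kappa^{1/q}$ has a dense subfield of the form $\kappa'(T)$, where $\kappa'$ is a finite extension of $\kappa^{1/q}$.
\end{lemma}

\begin{proof}
For large $q$, the field $F\kappa^{1/q}$ is the function field of a smooth curve over $\kappa^{1/q}$. Let $k$ be the completion of $\kappa^{1/q}$. The absolute value defines a point $x$ of type 1 or 4 on the associated $k$-analytic curve, and $\mathcal H(x)$ is the completion of $F\kappa^{1/q}$.

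Every finite purely inseparable extension of $k$ lies in some $k^{1/q'}$, which is finite over $k$ and is the completion of $\kappa^{1/qq'}$. After increasing $q$, we may therefore assume that $\ell(T)$ is dense in $\mathcal H(x)$, with $\ell$ finite and separable over $k$. Here $T=0$ if $\mathcal H(x)$ is finite over $k$; otherwise $T$ is a coordinate on the disc given by Temkin's theorem. By Krasner's lemma, $\ell$ is the completion of a finite extension $\kappa'$ of $\kappa^{1/q}$.
\end{proof}

\begin{definition}
Let $K\in\KK$. A finitely generated real valued extension $F$ of $K$ is {\bf admissible} if $\tilde F$ is separable over $\tilde K$ and the perfect hull of $\tilde K$ is existentially closed in the perfect hull of $\tilde F$.
\end{definition}

\begin{remark}\label{adm}
Suppose that $F$ is admissible over $K$. Then so is every finitely generated real valued extension of $K$ whose residue field embeds in $\tilde F$ over $\tilde K$. Applying the Frobenius isomorphism, we also see that $K^{1/q}\in\KK$ and that $F^{1/q}$ is admissible over $K^{1/q}$.
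\end{remark}

\begin{proposition}\label{main}
If $K\in\KK$ and $F$ is admissible over $K$, then $K\ec F$.
\end{proposition}

\begin{proof}
We use induction on the transcendence degree $n$ of $F$ over $K$, for all $K\in\KK$ at once. By Corollary \ref{descentq}, it is enough to find $q$ such that
\begin{equation}\label{goal}
K^{1/q}\ec FK^{1/q}.
\end{equation}
Let $r\le n$ be the sum of the rational rank of $|F^*|/|K^*|$ and the transcendence degree of $\tilde F$ over $\tilde K$.

\smallskip
\noindent{\bf Case 1:} $r=n$. This includes the case $n=0$. The field $\tilde F$ is finitely generated and separable over $\tilde K$, so it is the function field of a smooth affine $\tilde K$-variety. By admissibility, this variety has a point over the perfect hull of $\tilde K$, and hence over some $\tilde K^{1/q}$. A large field is existentially closed in the function field of any integral variety with a smooth rational point \cite{Pop}. Thus $\tilde K^{1/q}$ is existentially closed in $\tilde F\tilde K^{1/q}$, which is the residue field of $FK^{1/q}$.

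The value group of $K^{1/q}$ is non-trivial and divisible, so it is existentially closed in every ordered abelian group containing it. Extensions without transcendence defect (that is, with $r=n$) of henselian defectless fields satisfy the existential Ax--Kochen--Ershov principle \cite{K16}. This gives (\ref{goal}).

\smallskip
\noindent{\bf Case 2:} $r<n$. Choose a finitely generated field $K\subset\kappa\subset F$, of transcendence degree $n-1$ over $K$, such that $\kappa\subset F$ is valuation-algebraic. Take $q$, $\kappa'$ and $T$ as in Lemma \ref{temkin}. The extension $\kappa'\subset\kappa'(T)$ is valuation-algebraic. Since $F\kappa^{1/q}\subset F^{1/q}$, the residue field of $\kappa'(T)$ is contained in that of $F^{1/q}$.

Let $g$ be a system over $K^{1/q}$ with a zero in $\OO_{\kappa'(T)}$, and let $E$ be the finite extension of $\kappa'$ given by Proposition \ref{keypol}. By Remark \ref{adm}, $E$ is admissible over $K^{1/q}$. Its transcendence degree is $n-1$, so by the induction hypothesis $g$ has a zero in $\OO_{K^{1/q}}$. This proves that $K^{1/q}\ec\kappa'(T)$.

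By Lemma \ref{syntax} (2), the completion of $\kappa'(T)$ embeds isometrically over $K^{1/q}$ in a metric ultrapower of $K^{1/q}$. This completion contains $FK^{1/q}$. Now Lemma \ref{closed} (2) and Lemma \ref{syntax} (1) give (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
If $K$ is perfect, it is a tame field with non-trivial divisible value group, and the result is contained in \cite{K16}. Otherwise $K\in\KK$. Since $\tilde K$ is existentially closed in $\tilde L$, the field $\tilde L$ embeds over $\tilde K$ in an ultrapower of $\tilde K$. Hence $\tilde L$ is separable over $\tilde K$, and its perfect hull embeds in an ultrapower of the perfect hull of $\tilde K$. Thus every finitely generated subextension of $K\subset L$ is admissible. An existential sentence that holds in $L$ holds in one of these subextensions, and therefore in $K$ by Proposition \ref{main}.
\end{proof}

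\end{document}
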